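\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{cleveref}

\title{The Vershik--Kerov theorem in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symmetric functions, modular representations, Plancherel measure, core partitions, Hecke algebras}
\subjclass{20C30, 20C20, 05E05}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{exam}{Example}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem{rema}{Remark}
\Crefname{prop}{Proposition}{Propositions}
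\Crefname{coro}{Corollary}{Corollaries}

\begin{document}

\begin{abstract}
Vershik and Kerov proved that the largest irreducible complex representation of $\Sym_n$ has dimension $\sqrt{n!}\exp(-\Theta(\sqrt n))$. We show that this estimate holds in characteristic~$p$ exactly when $p$ is at least of order $n^{1/6}$. More precisely, the largest irreducible representation of $\Sym_n$ in characteristic~$p$ has dimension $\sqrt{n!}\exp(-\Theta(\sqrt n+n/p^3))$, with constants that depend on neither $n$ nor~$p$. The same holds for Iwahori--Hecke algebras of type~$A$ over any field, with $p$ replaced by the quantum characteristic.

The upper bound comes from a theorem about Schur positive symmetric functions that do not involve a given power sum. The lower bound comes from a family of core partitions built from the van der Corput sequence.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and let $p$ be zero or a prime. Write $b_p(n)$ for the largest dimension of an irreducible representation of the symmetric group $\Sym_n$ over a field of characteristic~$p$. How large is $b_p(n)$?

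For $p=0$, this question goes back to the 1954 computations of Bivins, Metropolis, Stein, and Wells \cite{BMSW}; see also McKay \cite{McKay}. In 1985, Vershik and Kerov \cite{VK} proved that there are constants $c_0,C_0>0$ with
\begin{equation}\label{equation:vk}
\sqrt{n!}\,\exp(-C_0\sqrt n)\le b_0(n)\le\sqrt{n!}\,\exp(-c_0\sqrt n).
\end{equation}
In 2026, Aggarwal and Elboim \cite{AE} showed that $n^{-1/2}\log(\sqrt{n!}/b_0(n))$ converges. Both papers rest on the hook length formula and the limit shape of Logan--Shepp \cite{LS} and Vershik--Kerov.

If $p>n$, then $b_p(n)=b_0(n)$. For $0<p\le n$, no analogue of the hook length formula is known. Earlier estimates mostly concern small representations \cite{James,KMT}. Among results on large ones, Malle \cite{Malle} obtained lower bounds for $p=2$ in his work on Willems' conjecture, and Rostam \cite{Rostam1,Rostam2} studied the $p$-core and the $p$-regularization of a Plancherel random partition for fixed~$p$. We will answer the question for all $p$ and $n$ simultaneously, to the same precision as \eqref{equation:vk}.

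\begin{restatable}{theorem}{mainthm}\label{theorem:main}
There are absolute constants $c,C>0$ such that for every prime $p$ and every $n\ge2$,
\[
\sqrt{n!}\,\exp\left(-C\left(\sqrt n+\frac n{p^3}\right)\right)\le b_p(n)\le\sqrt{n!}\,\exp\left(-c\left(\sqrt n+\frac n{p^3}\right)\right).
\]
\end{restatable}

In particular, if $p$ varies with $n$, then $b_p(n)$ satisfies an estimate of the form \eqref{equation:vk} if and only if $p/n^{1/6}$ is bounded away from zero. This threshold is far below $\sqrt n$, where the Sylow $p$-subgroups of $\Sym_n$ become abelian. We do not determine the best constants $c$ and~$C$.

In \Cref{section:deformation}, we will deform the Plancherel measure in the direction of a power sum $\pp_m$ and estimate how far the deformation moves a typical partition. In \Cref{section:constituents}, we will use the estimate to prove the following theorem, which applies to every column of the decomposition matrix.

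\begin{restatable}{theorem}{constituent}\label{theorem:constituent}
There are absolute constants $m_0\in\Z_{>0}$ and $c_1>0$ with the following property. Let $m\ge m_0$ and $n\ge m^6$, and let $P$ be a nonzero Schur positive symmetric function, homogeneous of degree $n$, with $\pp_m^\perp P=0$. Then some $s_\lambda$ appearing in $P$ satisfies
\[f^\lambda\le2n^{1/4}\sqrt{n!}\,\exp(-c_1n/m^3).\]
\end{restatable}

Here $f^\lambda$ is the number of standard Young tableaux of shape~$\lambda$. In \Cref{section:cores}, we will construct the partitions that give the lower bound.

\begin{restatable}{theorem}{cores}\label{theorem:cores}
There is an absolute constant $C$ such that for all integers $m,n\ge2$, there exists an $m$-core $\kappa$ with $|\kappa|\le n$ and
\[f^\kappa\ge\sqrt{n!}\,\exp\left(-C\left(\sqrt n+\frac n{m^3}\right)\right).\]
\end{restatable}

Finally, in \Cref{section:modular}, we will deduce \Cref{theorem:main}, apply it to decomposition numbers (\Cref{corollary:decomposition}), and extend it to Hecke algebras (\Cref{theorem:hecke}).

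\section{Preliminaries}\label{section:preliminaries}
We refer to \cite[Chapter~I]{Macdonald} for symmetric functions and to \cite{JK} for symmetric groups. All constants implied by $O(\cdot)$ and $\Theta(\cdot)$ are absolute. We write $a_+=\max(a,0)$.

Let $s_\lambda$ denote a Schur function and $\pp_k$ a power sum. The Schur functions are orthonormal for the Hall inner product, and the adjoint of multiplication by $\pp_k$ is $\pp_k^\perp=k\,\partial/\partial\pp_k$. For a symmetric power series $\Phi$ with real coefficients, let $\Phi(\lambda)$ be the coefficient of $s_\lambda$ and let $\|\Phi\|^2=\sum_\lambda\Phi(\lambda)^2$. Then $s_\lambda$ \emph{appears} in $\Phi$ if $\Phi(\lambda)\neq0$, and $\Phi$ is \emph{Schur positive} if no $\Phi(\lambda)$ is negative. We call $\Phi$ \emph{rapidly decaying} if $\sum_\lambda R^{|\lambda|}\Phi(\lambda)^2<\infty$ for every $R>0$.

A \emph{bead set} is a set $B\subseteq\Z$ that contains all sufficiently negative integers and no sufficiently positive ones. Its elements are \emph{beads}, and the other integers are \emph{gaps}. Every bead set is a translate of $B(\lambda)=\{\lambda_i-i\colon i\ge1\}$ for a unique partition $\lambda=\lambda(B)$. The boxes of $\lambda$ correspond to the pairs $x<y$ with $x$ a gap and $y$ a bead, and the hook length of such a box is $y-x$. Thus, $\lambda$ is an \emph{$m$-core} if and only if $B-m\subseteq B$.

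We will use the infinite wedge formalism \cite[Appendix~A]{Okounkov}. On the real Hilbert space with orthonormal basis indexed by bead sets, there are operators $\psi_x$ ($x\in\Z$), which insert a bead at $x$ with a sign, satisfying $\psi_x\psi_y^*+\psi_y^*\psi_x=\delta_{xy}$. Identify $s_\lambda$ with the basis vector $B(\lambda)$ and put $E_{x,y}=\psi_x\psi_y^*$. The Murnaghan--Nakayama rule says that
\begin{equation}\label{equation:mn}
\pp_k=\sum_xE_{x+k,x},\qquad\pp_k^\perp=\sum_xE_{x,x+k}\qquad(k\ge1).
\end{equation}
The \emph{degree operator} $N=\sum_xx(E_{x,x}-\one_{x<0})$ multiplies $s_\lambda$ by $|\lambda|$.

\begin{defi}
Let $\Phi$ be rapidly decaying with $\|\Phi\|=1$. Its \emph{correlation matrix} is $\gamma(x,y)=\langle\Phi,E_{x,y}\Phi\rangle$.
\end{defi}

The matrices $\gamma$ and $I-\gamma$ are the Gram matrices of the vectors $\psi_x^*\Phi$ and $\psi_x\Phi$, respectively. Hence, $\gamma$ is symmetric and $0\le\gamma\le I$. If $k\ge0$ and $|x|>|\lambda|+k$, then $E_{x,x+k}s_\lambda=\delta_{k0}\one_{x<0}s_\lambda$. So for fixed $k$, the difference $\gamma(x,x+k)-\delta_{k0}\one_{x<0}$ decays faster than exponentially in $|x|$. This justifies the rearrangements of sums below.

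\section{A deformed Plancherel measure: definition and basic estimates}\label{section:deformation}
\begin{defi}
Fix an integer $m\ge2$ and a real number $\theta>0$. For $t\in\R$, let
\[\Psi_t=\exp\left(\theta\pp_1+\frac tm\pp_m\right).\]
\end{defi}

The series $\Psi_t$ is rapidly decaying, and
\begin{equation}\label{equation:psi}
\log\|\Psi_t\|=\frac{\theta^2}2+\frac{t^2}{2m},\qquad\Psi_0(\lambda)=\frac{\theta^{|\lambda|}f^\lambda}{|\lambda|!}.
\end{equation}
The weights $\Psi_t(\lambda)^2/\|\Psi_t\|^2$ form a Schur measure in the sense of \cite{Okounkov}, which for $t=0$ is the Poissonized Plancherel measure. Since $\pp_1^\perp\Psi_t=\theta\Psi_t$, $\pp_m^\perp\Psi_t=t\Psi_t$, and $N\Psi_t=(\theta\pp_1+t\pp_m)\Psi_t$, we have
\begin{equation}\label{equation:eigen}
\bigl(\theta(\pp_1+\pp_1^\perp)+t(\pp_m+\pp_m^\perp)-N\bigr)\Psi_t=(\theta^2+t^2)\Psi_t.
\end{equation}

We will detect the effect of $t$ with an oscillating statistic. Fix, once and for all, a smooth function $\chi\colon(0,\pi)\to[0,1]$ with compact support whose mean $\bar\chi=\frac1\pi\int_0^\pi\chi$ is at least $0.99$. For $|X|<2\theta$, let $\alpha=\alpha(X)=\arccos(X/2\theta)$ and
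\[h(X)=\chi(\alpha)\cos m\alpha,\]
and let $h(X)=0$ for $|X|\ge2\theta$. Define
\[H(\lambda)=\sum_{x\in B(\lambda)}h(x),\qquad H_0=\frac1\pi\int_{-2\theta}^{2\theta}h(X)\alpha(X)\,dX.\]
We regard $H$ as a bounded operator that is diagonal in the Schur basis.

\begin{prop}\label{proposition:moment}
For every $\varepsilon>0$, there exists $\delta\in(0,1)$ with the following property. Let $m\ge\delta^{-6}$, $\theta\ge m^3$, and $T=\delta\theta/m$. If $0\le t\le T$ and $|\beta|\le2T/m$, then
\[
\log\|\exp(\beta H)\Psi_t\|\le\frac{\theta^2}2+\frac{t^2}{2m}+\beta(H_0+\bar\chi t)+\frac{m\beta^2}4+\varepsilon T|\beta|.
\]
\end{prop}

The proof borrows two devices from the theory of Schr\"odinger operators. We conjugate the eigenvalue equation \eqref{equation:eigen} by an exponential weight, as in Agmon's method \cite{Agmon}, and then bound the result using coherent states, as in \cite{Lieb}. The following lemma carries out the second step.

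\begin{lemma}\label{lemma:smoothing}
Let $\Phi$ be rapidly decaying with $\|\Phi\|=1$, let $\gamma$ be its correlation matrix, and let $L$ be a positive integer. There are numbers $\omega_k=1+O(k^2/L^2)$ and a continuous function $W\colon\R\times[0,\pi]\to[0,1]$ whose Fourier coefficients $W_k(X)=\frac1\pi\int_0^\pi W(X,\phi)\cos k\phi\,d\phi$ satisfy the following.
\begin{enumerate}[label=(\alph*)]
\item For $k\ge1$, we have $\int W_k(X)\,dX=\omega_k\sum_x\gamma(x,x+k)$.
\item We have $\int X(W_0(X)-\one_{X<0})\,dX=\langle\Phi,N\Phi\rangle+O(L^2)$.
\item If $k\ge0$ and $a$ is a smooth function supported in an interval of length $A\ge L$, then
\[\int a(X)W_k(X)\,dX=\omega_k\sum_xa(x+k/2)\gamma(x,x+k)+O(AL^2\sup|a''|).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta(y)=L^{-1/2}\cos(\pi y/2L)$ for $|y|\le L$ and $\eta(y)=0$ otherwise. Then $\sum_{x\in\Z}\eta(x-X)^2=1$ for every $X\in\R$, and $\int\eta^2=1$. Define
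\[W(X,\phi)=\sum_{x,y}\gamma(x,y)\eta(x-X)\eta(y-X)\cos((x-y)\phi).\]
This is the value of the Hermitian form $\gamma$ at the unit vector with coordinates $\eta(x-X)\exp(ix\phi)$, so $0\le W\le1$. Moreover,
\[W_k(X)=\sum_x\gamma(x,x+k)\,\eta(x-X)\eta(x+k-X).\]
As a function of $X$, the weight $\eta(x-X)\eta(x+k-X)$ is nonnegative, symmetric about $x+k/2$, and supported within distance $L$ of that point. Its integral is
\[\omega_k=1-\frac12\int(\eta(y+k)-\eta(y))^2\,dy=1+O(k^2/L^2).\]
This gives (a). Part (c) follows from Taylor's theorem, because $|\gamma(x,y)|\le1$ and only $O(A)$ values of $x$ contribute. For (b), we have
\[\langle\Phi,N\Phi\rangle=\int X\Bigl(W_0(X)-\sum_{x<0}\eta(x-X)^2\Bigr)dX,\]
and the sum over $x<0$ equals $\one_{X<0}$ whenever $|X|>L$.
\end{proof}

\begin{proof}[Proof of \Cref{proposition:moment}]
Throughout, we assume that $\delta$ is smaller than a suitable absolute constant. Let $\Phi$ be the unit vector in the direction of $\exp(\beta H)\Psi_t$, let $\gamma$ be its correlation matrix, and let
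\[\overline H=\langle\Phi,H\Phi\rangle=\sum_xh(x)\gamma(x,x).\]
Then $\overline H$ is the derivative of $\log\|\exp(\beta H)\Psi_t\|$ with respect to~$\beta$. By \eqref{equation:psi}, it is therefore enough to prove that
\begin{equation}\label{equation:mean}
|\overline H-H_0-\bar\chi t|\le\frac{m|\beta|}2+O(\sqrt\delta\,T).
\end{equation}

\emph{Step 1: an exact identity.} For $k\in\{1,m\}$, let
\[a_k(X)=\cosh\bigl(\beta h(X+k/2)-\beta h(X-k/2)\bigr)-1.\]
Conjugation by $\exp(\beta H)$ multiplies $E_{x,y}$ by $\exp(\beta h(x)-\beta h(y))$. Apply $\exp(\beta H)$ to \eqref{equation:eigen} and take the inner product with~$\Phi$. By \eqref{equation:mn} and the symmetry of $\gamma$,
\begin{multline}\label{equation:identity}
\theta^2+t^2=2\theta\sum_x(1+a_1(x+1/2))\gamma(x,x+1)\\
+2t\sum_x(1+a_m(x+m/2))\gamma(x,x+m)-\langle\Phi,N\Phi\rangle.
\end{multline}

\emph{Step 2: passing to an integral.} We have $h^{(j)}=O((m/\theta)^j)$ for $j\le3$, and $|\beta|m/\theta\le2\delta/m$. Hence,
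\begin{equation}\label{equation:ak}
a_k^{(j)}=O\bigl((\delta k/m)^2(m/\theta)^j\bigr)\qquad(j\le2).
\end{equation}
Let $s$ be a real number with $|s|\le3T$. Each of the functions $sh$, $\theta a_1$, and $ta_m$ is supported in an interval of length $O(\theta)$ and has second derivative $O(Tm^2/\theta^2)$.

Apply \Cref{lemma:smoothing} with $L=\lceil m^{5/4}\rceil$. Put $\theta'=\theta/\omega_1$ and $t'=t/\omega_m$, so that
\begin{equation}\label{equation:primes}
\theta'=\theta(1+O(m^{-5/2})),\qquad t'=t(1+O(m^{-1/2})),
\end{equation}
and define
\begin{align*}
Y(\phi)&=2\theta'\cos\phi+2t'\cos m\phi,\\
v(X,\phi)&=sh(X)+2\theta'a_1(X)\cos\phi+2t'a_m(X)\cos m\phi.
\end{align*}
After we add $s\overline H$ to both sides, \eqref{equation:identity} becomes
\begin{equation}\label{equation:integral}
\theta^2+t^2+s\overline H=\int_\R\left(\frac1\pi\int_0^\pi(Y+v-X)W\,d\phi+X\one_{X<0}\right)dX+O(m^{7/2}).
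\end{equation}
Since $0\le W\le1$, we have $(Y+v-X)W\le(Y+v-X)_+$. On the other hand,
\begin{equation}\label{equation:free}
\int_\R\left(\frac1\pi\int_0^\pi(Y-X)_+\,d\phi+X\one_{X<0}\right)dX=\frac1\pi\int_0^\pi\frac{Y^2}2\,d\phi=\theta'^2+t'^2.
\end{equation}
Indeed, $Y$ has mean zero, so the outer integrand vanishes for $|X|>R=\max|Y|$, and the integral of $(Y-X)_++X\one_{X<0}$ over $[-R,R]$ is $Y^2/2+RY$.

Both $m^{7/2}$ and $\theta'^2+t'^2-\theta^2-t^2$ are $O(\theta^2m^{-5/2})$, which is $O(\delta T^2)$ because $m\ge\delta^{-6}$. Subtracting \eqref{equation:free} from \eqref{equation:integral}, we obtain
\begin{equation}\label{equation:bathtub}
s\overline H\le\frac1\pi\int_\R K(X)\,dX+O(\delta T^2),
\end{equation}
where
\[K(X)=\int_0^\pi\bigl((Y+v-X)_+-(Y-X)_+\bigr)d\phi.\]

\emph{Step 3: estimating $K$.} We have $K(X)=0$ unless $X$ is within $m/2$ of the support of~$h$. So we may assume that $X=2\theta\cos\alpha$, with $\sin\alpha$ bounded below by a positive absolute constant. By \eqref{equation:ak} and \eqref{equation:primes},
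\[v=sh(X)+O(\delta^2T),\qquad Y=2\theta\cos\phi+2t\cos m\phi+O(\delta T).\]
In particular, $|v|\le4T$. Every $\phi$ with $|Y(\phi)-X|\le4T$ lies in an interval about $\alpha$ of length $O(T/\theta)=O(\delta/m)$. Because $mt'=O(\delta\theta)$, on this interval we have
\begin{equation}\label{equation:slope}
\frac{dY}{d\phi}=-2\theta\sin\alpha\,(1+O(\delta)).
\end{equation}
Hence, $Y-X$ has a unique zero $\phi_X$ in $[0,\pi]$, and it is positive exactly for $\phi<\phi_X$. Since $\cos m\phi_X=\cos m\alpha+O(\delta)$, the equation $Y(\phi_X)=X$ gives
\begin{equation}\label{equation:zero}
2\theta\sin\alpha\,(\phi_X-\alpha)=2t\cos m\alpha+O(\delta T).
\end{equation}

Write $(y+v)_+-y_+=v\one_{y>0}+Q(y,v)$. Then
\[
K(X)=sh\phi_X+2\theta'a_1\sin\phi_X+\frac{2t'a_m\sin m\phi_X}m+\int_0^\pi Q(Y-X,v)\,d\phi.
\]
We estimate the four terms after multiplying each by $2\theta\sin\alpha=|dX/d\alpha|$.
\begin{itemize}
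\item By \eqref{equation:zero}, the first is $2\theta\sin\alpha\cdot sh\alpha+2st\chi(\alpha)\cos^2m\alpha+O(\delta T^2)$.
\item We have $2a_1=\beta^2h'^2+O(\delta T^2/\theta^2)$ and $2\theta\sin\alpha\cdot h'=m\chi(\alpha)\sin m\alpha+O(1)$. So the second is $\frac12m^2\beta^2\chi(\alpha)^2\sin^2m\alpha+O(\delta T^2)$.
\item By \eqref{equation:ak}, the third is $O(\delta^2T\theta/m)=O(\delta T^2)$.
\item The function $Q(y,v)$ vanishes unless $|y|\le|v|$, it is $1$-Lipschitz in $v$, and $\int Q(y,v)\,dy=v^2/2$. Replace $v$ by $sh(X)$ and change variables using \eqref{equation:slope}. This shows that the fourth is $\frac12s^2\chi(\alpha)^2\cos^2m\alpha+O(\delta T^2)$.
\end{itemize}
Now, integrate over~$\alpha$. Since $\chi\le1$ and $\frac2\pi\int_0^\pi\chi(\alpha)\cos^2m\alpha\,d\alpha=\bar\chi+O(1/m)$, the inequality \eqref{equation:bathtub} yields
\[s(\overline H-H_0-\bar\chi t)\le\frac{m^2\beta^2+s^2}4+O(\delta T^2).\]
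Taking $s=\pm(m|\beta|+\sqrt\delta\,T)$ proves \eqref{equation:mean}.
\end{proof}

\section{Small constituents of Schur positive functions}\label{section:constituents}
A symmetric function that does not involve $\pp_m$ cannot distinguish $\Psi_t$ from $\Psi_0$, whereas the statistic $H$ can. In this section, we will play these two facts against each other.

\constituent*

\begin{proof}
Let $\delta$ be given by \Cref{proposition:moment} for $\varepsilon=1/200$, and let $m_0=\lceil\delta^{-6}\rceil$. Take $\theta=\sqrt n\ge m^3$ and $T=\delta\theta/m$.

The series $\Psi_T-\Psi_0$ is a multiple of $\pp_m$, so $\langle P,\Psi_T-\Psi_0\rangle=0$. Because $P$ is nonzero and Schur positive, some $s_\lambda$ appearing in $P$ satisfies
\[0<\Psi_0(\lambda)\le\Psi_T(\lambda).\]
Therefore, for $t\in\{0,T\}$ and every $\beta$,
\begin{equation}\label{equation:chernoff}
\log\Psi_0(\lambda)+\beta H(\lambda)\le\log\|\exp(\beta H)\Psi_t\|.
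\end{equation}
Define $y$ and $z$ by
\[H(\lambda)=H_0+yT,\qquad\log\Psi_0(\lambda)=\frac{\theta^2}2-z\frac{T^2}m.\]
Apply \Cref{proposition:moment} to \eqref{equation:chernoff}, first with $(t,\beta)=(T,-2T/m)$ and then with $(t,\beta)=(0,T/2m)$. After dividing by $T^2/m$, we obtain
\[-z-2y\le\frac32-2\bar\chi+2\varepsilon,\qquad-z+\frac y2\le\frac1{16}+\frac\varepsilon2.\]
Adding four times the second inequality to the first gives
\[-5z\le\frac74-2\bar\chi+4\varepsilon\le-\frac15.\]
So $z\ge1/25$. By \eqref{equation:psi},
\[\frac{f^\lambda}{\sqrt{n!}}\le\left(\frac{n!\exp(n)}{n^n}\right)^{1/2}\exp\left(-\frac{\delta^2n}{25m^3}\right).\]
By Stirling's formula, the first factor is at most $2n^{1/4}$. Thus, we may take $c_1=\delta^2/25$.
\end{proof}

\section{Construction of large cores}\label{section:cores}
In this section, we will construct cores whose beads closely follow the density of the Logan--Shepp--Vershik--Kerov limit shape. For $\theta>0$, this density is
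\[\rho(x)=\frac1\pi\arccos\frac x{2\theta}\qquad(|x|\le2\theta),\]
extended by $1$ to the left and by $0$ to the right. Our goal is the following.

\cores*

For a bead set $B$, let $\sigma_B$ be the indicator function of $\bigcup_{x\in B}[x,x+1)$, and let $g_B=\sigma_B-\rho$. Our first lemma is a form of the hook integral expansion of Vershik and Kerov \cite{VK}. We include a proof because we need a version in which $\theta$ is not tied to the size of the partition.

\begin{lemma}\label{lemma:hook}
Let $\theta\ge1$ and $A=4\theta+2$. Let $B$ be a bead set such that $g=g_B$ vanishes outside $[-2\theta-1,2\theta+1]$, and let $\lambda=\lambda(B)$. Put
\[V(r)=\int_\R\left(\int_x^{x+r}g\right)^2dx.\]
Then
\[\log\frac{\sqrt{|\lambda|!}}{f^\lambda}\le\frac12\int_0^A\frac{V(r)}{r^2}\,dr+\frac{V(A)}{2A}+O(\theta).\]
\end{lemma}
\begin{proof}
Consider the quadratic functional
\[J(\sigma)=\iint_{x<y}(1-\sigma(x))\sigma(y)\log\frac\theta{y-x}\,dx\,dy.\]
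A box of $\lambda$ with hook length $r$ contributes $\log(\theta/r)+O(r^{-2})$ to $J(\sigma_B)$, and there are at most $A$ such boxes for each~$r$. By the hook length formula and the inequality $\theta^{2k}/k!\le\exp(\theta^2)$,
\begin{equation}\label{equation:hookintegral}
J(\sigma_B)=\log\frac{\theta^{|\lambda|}f^\lambda}{|\lambda|!}+O(\theta)\le\log\frac{f^\lambda}{\sqrt{|\lambda|!}}+\frac{\theta^2}2+O(\theta).
\end{equation}

Let $Z=2\theta\cos\alpha$ and $Z'=2\theta\cos\alpha'$, with $\alpha,\alpha'$ independent and uniform on $[0,\pi]$. Then $\rho(x)$ is the probability that $Z>x$. Expanding $J(\rho+g)$, we find that
\begin{equation}\label{equation:expansion}
J(\sigma_B)=J(\rho)+\int gU-\frac12\iint g(x)g(y)\log\frac\theta{|x-y|}\,dx\,dy,
\end{equation}
where
\begin{align*}
U(y)&=\E\int_0^{y-Z}\log\frac\theta{|r|}\,dr,\\
J(\rho)&=\frac12\E\left[\frac{(Z-Z')^2}2\log\frac\theta{|Z-Z'|}+\frac{3(Z-Z')^2}4\right].
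\end{align*}
We use the classical Fourier series
\[\log\frac\theta{|Z-Z'|}=\sum_{k\ge1}\frac2k\cos k\alpha\cos k\alpha'.\]
It gives $\E[(Z-Z')^2\log(\theta/|Z-Z'|)]=-4\theta^2$. Since $\E[(Z-Z')^2]=4\theta^2$, we get $J(\rho)=\theta^2/2$. The series also shows that $U'=0$ on $[-2\theta,2\theta]$. As $U$ is odd, it vanishes on this interval. Outside it, $U'(y)=-\operatorname{arccosh}(|y|/2\theta)$. Hence, $\int gU=O(1)$.

For the last term of \eqref{equation:expansion}, observe that $V(r)=\iint g(x)g(y)(r-|x-y|)_+\,dx\,dy$ and that
\[\log\frac\theta u=\int_0^A\frac{(r-u)_+}{r^2}\,dr+\frac{A-u}A-\log\frac A\theta\qquad(0<u\le A).\]
Since $A>\theta$, the double integral in \eqref{equation:expansion} is at most $\int_0^AV(r)r^{-2}\,dr+V(A)/A$. Combining this with \eqref{equation:hookintegral} completes the proof.
\end{proof}

An $m$-core is specified by choosing, in each residue class modulo $m$, the point where the beads stop. To make $V(r)$ small at every scale, we must spread the early and late stopping points evenly among the residues. We do so with the \emph{van der Corput sequence} \cite[Chapter~2]{KN}: if $x=\sum_ix_i2^i$ is the binary expansion of $x\ge0$, let $\nu(x)=\sum_ix_i2^{-i-1}$.

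\begin{defi}\label{definition:ranks}
Let $S$ be a finite interval of nonnegative integers. For $x\in S$, let $u_x=(k-\frac12)/|S|$, where $\nu(x)$ is the $k$th smallest element of $\nu(S)$.
\end{defi}

\begin{exam}
If $S=\{0,\ldots,5\}$, then the values of $\nu$ are $0,\frac12,\frac14,\frac34,\frac18,\frac58$. So $(u_0,\ldots,u_5)=\frac1{12}(1,7,5,11,3,9)$.
\end{exam}

\begin{lemma}\label{lemma:corput}
Let $I\subseteq S$ be a nonempty interval and let $a\in[0,1]$. The number of $x\in I$ with $u_x<a$ is $a|I|+O(\log(|I|+1))$. If $I=S$, then the error is $O(1)$. The same holds for the condition $u_x\le a$.
\end{lemma}
\begin{proof}
The case $I=S$ is clear. On a dyadic block $[i2^j,(i+1)2^j)$, the function $\nu$ takes exactly one value in each of the $2^j$ intervals $[k2^{-j},(k+1)2^{-j})\subseteq[0,1)$. Since $I$ is a disjoint union of $O(\log(|I|+1))$ dyadic blocks, for every $a'\in[0,1]$ we have
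\[\#\{x\in I\colon\nu(x)<a'\}=a'|I|+O(\log(|I|+1)).\]
On $S$, either condition on $u_x$ is equivalent to $\nu(x)<a'$ for some $a'$. Taking $I=S$ shows that $a'=a+O(\log(|S|+1)/|S|)$. The result follows because $\log(r+1)/r$ is decreasing in~$r$.
\end{proof}

For the rest of the section, let $n$ be larger than a suitable absolute constant, and let
\[\ell=\min(m,\lfloor n^{1/4}\rfloor),\qquad\sqrt n/5\le\theta\le5\sqrt n,\qquad A=4\theta+2.\]
Divide $\{0,\ldots,m-1\}$ into intervals whose sizes lie in $[\ell,2\ell)$. Define $u_x$ on each of these intervals as above, and extend it to all $x\in\Z$ with period~$m$. We call the translates of these intervals by multiples of $m$ \emph{segments}.

\begin{defi}
A bead set $B$ is \emph{$\theta$-admissible} if
\[\{x\colon x<2\theta\cos\pi u_x\}\subseteq B\subseteq\{x\colon x\le2\theta\cos\pi u_x\}.\]
Equivalently, $x$ is a bead if $u_x<\rho(x)$ and a gap if $u_x>\rho(x)$.
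\end{defi}

Because $u_x$ has period $m$, an admissible set satisfies $B-m\subseteq B$. So $\lambda(B)$ is an $m$-core.

\begin{lemma}\label{lemma:discrepancy}
Let $B$ be $\theta$-admissible and let $M=\theta/\ell^2+\ell$. For $x\in\R$ and $0<r\le A$, we have
\begin{equation}\label{equation:discrepancy}
\int_x^{x+r}g_B=O\Bigl(\log(r+1)+\min(r/\ell,M)+\ell\,(\rho(x)-\rho(x+r))\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Since $|g_B|\le1$, we may assume that $r\ge1$. Let $I=[x,x+r)\cap\Z$. As $\rho$ is monotone, the integral is $|B\cap I|-\sum_{y\in I}\rho(y)+O(1)$.

Cut $I$ into $O(r/\ell)$ whole segments and at most two parts of segments. On each piece $I'$, the set $B$ contains all $y$ with $u_y<\min_{I'}\rho$ and no $y$ with $u_y>\max_{I'}\rho$. By \Cref{lemma:corput}, the absolute value of the contribution of $I'$ is at most $2\ell(\max_{I'}\rho-\min_{I'}\rho)$, plus $O(1)$ if $I'$ is a whole segment and $O(\log(r+1))$ otherwise. Summing over the pieces proves \eqref{equation:discrepancy} with $r/\ell$ in place of $\min(r/\ell,M)$.

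If $\ell=\lfloor n^{1/4}\rfloor$, then $r/\ell=O(\ell)=O(M)$ and we are done. Otherwise, $\ell=m$, and it is enough to show that $\int_x^\infty g_B=O(M)$ for all~$x$. Let $F(u)=(2\theta\cos\pi u-x)_+$. Counting the beads in each residue class separately gives
\[\int_x^\infty\sigma_B=\frac1m\sum_{k=1}^mF\left(\frac{k-1/2}m\right)+O(m),\qquad\text{while}\qquad\int_x^\infty\rho=\int_0^1F.\]
The derivative of $F$ has total variation $O(\theta)$, so the error in the midpoint rule is $O(\theta/m^2)$. Hence, the two integrals differ by $O(M)$.
\end{proof}

It remains to control the size of the core. Changing a single bead may change the size by an amount of order $\sqrt n$, which is too coarse for us. The next lemma divides such a change into smaller steps.

\begin{lemma}\label{lemma:size}
There exist $\theta\in[\sqrt n/5,5\sqrt n]$ and a bead set $B$ with the following properties.
\begin{enumerate}[label=(\alph*)]
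\item The partition $\lambda(B)$ is an $m$-core.
\item The function $g_B$ vanishes outside $[-2\theta-1,2\theta+1]$ and satisfies \eqref{equation:discrepancy}.
\item We have $n-O(\sqrt n/m+1)\le|\lambda(B)|\le n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be $\theta$-admissible. It has no gap below $-2\theta$ and no bead above $2\theta$, so $|\lambda(B)|\le(4\theta+1)^2/4$. At least a quarter of the elements of any segment have $u_x\le1/3$, and such an $x$ is a bead if $x<\theta$. Likewise, at least a quarter have $u_x\ge2/3$, and such an $x$ is a gap if $x>-\theta$. Counting gaps in $(-\theta,0)$ and beads in $[0,\theta)$ gives $|\lambda(B)|\ge(\theta/4-O(\ell))^2$. Thus, $|\lambda(B)|<n$ if $\theta=\sqrt n/5$, and $|\lambda(B)|>n$ if $\theta=5\sqrt n$.

As $\theta$ increases between these values, the set $\{x\colon x<2\theta\cos\pi u_x\}$ changes finitely many times. Making simultaneous changes one element at a time, we obtain a finite sequence of bead sets in which any two neighbors have the form $B$ and $B\cup\{x\}$, in some order. Here $x\notin B$, both sets are $\theta$-admissible for the same $\theta$, and $|x|\le2\theta$.

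We now interpolate between $B$ and $B\cup\{x\}$. The beads of $B$ congruent to $x$ modulo $m$ are $x-m,x-2m,\ldots$. For $0\le j<m$, let $B_j$ be the image of $B$ under the permutation of $\Z$ that adds $j$ to the integers congruent to $x$, subtracts $1$ from the integers congruent to $x+1,\ldots,x+j$, and fixes all others. Then $B_0=B$ and $B_{m-1}=(B\cup\{x\})-1$, so $\lambda(B_{m-1})=\lambda(B\cup\{x\})$.

The permutation commutes with translation by $m$, so $B_j$ satisfies (a). The set $B_j$ has no bead above $2\theta$ and no gap below $-2\theta-1$. At most one integer is moved across any given point in each direction, so the integrals of $g_{B_j}$ and $g_B$ over an interval of length $r$ differ by $O(\min(r,1))$. By \Cref{lemma:discrepancy}, $B_j$ satisfies (b).

Finally, $B_{j+1}$ is obtained from $B_j$ by exchanging $y$ and $y+1$ for all $y\equiv x+j\pmod m$. Only $O(\theta/m+1)$ of these pairs consist of a bead and a gap, and each of them changes the size of the partition by one. So along the refined sequence, the size passes from below $n$ to above $n$ in steps of $O(\sqrt n/m+1)$. Some term therefore satisfies (c).
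\end{proof}

\begin{proof}[Proof of \Cref{theorem:cores}]
For bounded $n$, the empty partition works if $C$ is large enough. Otherwise, take $\theta$ and $B$ from \Cref{lemma:size} and let $\kappa=\lambda(B)$. We have $\rho(x)-\rho(x+r)=O(\sqrt{r/\theta})$, and the integral of this difference over $x$ is~$r$. Hence, \eqref{equation:discrepancy} gives
\[V(r)=O\bigl(\theta\log^2(r+1)+\theta\min(r/\ell,M)^2+\ell^2r^{3/2}\theta^{-1/2}\bigr)\qquad(0<r\le A).\]
By \Cref{lemma:hook},
\[\log\frac{\sqrt{|\kappa|!}}{f^\kappa}=O\left(\theta+\frac{\theta M}\ell+\ell^2\right)=O\left(\sqrt n+\frac n{m^3}\right).\]
By \Cref{lemma:size}(c), we also have $\log(n!/|\kappa|!)=O((\sqrt n/m+1)\log n)$. This is $O(\sqrt n)$ if $m\ge\log n$ and $O(n/m^3)$ if $m<\log n$. Adding the two estimates proves the theorem.
\end{proof}

\section{Modular representations}\label{section:modular}
We now translate \Cref{theorem:constituent,theorem:cores} into representation theory. Let $D$ be a simple $\Sym_n$-module in characteristic~$p$, and let the \emph{decomposition number} $d_{\lambda D}$ be its multiplicity in the Specht module $S^\lambda$, which has dimension $f^\lambda$. Define
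\[P_D=\sum_{|\lambda|=n}d_{\lambda D}s_\lambda.\]
We need three standard facts; see \cite[Chapter~6]{JK} and \cite[Chapters~2 and~3]{Navarro}.
\begin{enumerate}[label=(\roman*)]
\item The symmetric function $P_D$ is nonzero and Schur positive. If $s_\lambda$ appears in it, then $\dim D\le f^\lambda$.
\item If $p$ divides $m$, then $\pp_m^\perp P_D=0$. Indeed, $P_D$ is the Frobenius characteristic of the character of the projective cover of $D$, and this character vanishes on permutations of order divisible by~$p$.
\item If $\kappa$ is a $p$-core, then $S^\kappa$ is simple.
\end{enumerate}

\mainthm*

\begin{proof}
If $k\le n$ and $D$ is a simple $\Sym_k$-module, then $D$ embeds in the restriction of any simple quotient of $\operatorname{Ind}_{\Sym_k}^{\Sym_n}D$. Hence, $b_p(k)\le b_p(n)$. The lower bound now follows from (iii) and \Cref{theorem:cores} with $m=p$.

For the upper bound, let $\Delta=\log(\sqrt{n!}/b_p(n))$. By (i) and \eqref{equation:vk}, we have $\Delta\ge c_0\sqrt n$. It remains to show that $n/p^3=O(\Delta)$. Take $m=m_0p$. If $n<m^6$, then $n/p^3<m_0^3\sqrt n=O(\Delta)$. If $n\ge m^6$, then by (i) and (ii) we may apply \Cref{theorem:constituent} to $P_D$, where $\dim D=b_p(n)$. This gives
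\[\frac{c_1n}{m_0^3p^3}\le\Delta+\log(2n^{1/4})=O(\Delta).\qedhere\]
\end{proof}

\begin{rema}
By Clifford theory, the largest dimension of an absolutely irreducible representation of the alternating group in characteristic $p$ lies between $b_p(n)/2$ and $b_p(n)$. So it satisfies the same estimates.
\end{rema}

Below the threshold, a typical Specht module is much larger than any of its composition factors, which forces large decomposition numbers.

\begin{coro}\label{corollary:decomposition}
There is an absolute constant $c'>0$ such that the following hold whenever $p\le c'n^{1/6}$.
\begin{enumerate}[label=(\alph*)]
\item The quotient of $\mathbb F_p\Sym_n$ by its Jacobson radical has dimension $n!\exp(-\Theta(n/p^3))$.
\item Let $\lambda$ be a random partition of $n$, chosen with probability $(f^\lambda)^2/n!$. With probability at least $1-\exp(-3\sqrt n)$, we have
\[\max_Dd_{\lambda D}\ge\exp(c'n/p^3).\]
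\end{enumerate}
\end{coro}
\begin{proof}
There are at most $\exp(3\sqrt n)$ partitions of $n$, and hence at most that many simple modules, all of which are defined over $\mathbb F_p$. The dimension in (a) is $\sum_D(\dim D)^2$, which lies between $b_p(n)^2$ and $\exp(3\sqrt n)b_p(n)^2$.

For (b), with probability at least $1-\exp(-3\sqrt n)$ we have $f^\lambda\ge\sqrt{n!}\exp(-3\sqrt n)$. Since $f^\lambda=\sum_Dd_{\lambda D}\dim D$, this implies that
\[\max_Dd_{\lambda D}\ge\exp(-6\sqrt n)\frac{\sqrt{n!}}{b_p(n)}.\]
As $\sqrt n\le c'^3n/p^3$, both parts follow from \Cref{theorem:main} when $c'$ is small.
\end{proof}

The integer $m$ in \Cref{theorem:constituent,theorem:cores} need not be prime, and this allows one more application. Let $F$ be a field, let $q\in F^\times$, and let $\mathcal H_n$ be the Iwahori--Hecke algebra of $\Sym_n$ over $F$ with parameter~$q$. The \emph{quantum characteristic} is the least $e\ge2$ with $1+q+\cdots+q^{e-1}=0$. If there is no such $e$, then $\mathcal H_n$ is semisimple and \eqref{equation:vk} applies.

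\begin{theorem}\label{theorem:hecke}
Let $n\ge2$ and suppose that the quantum characteristic is~$e$. Then the largest dimension of a simple $\mathcal H_n$-module is
\[\sqrt{n!}\,\exp\left(-\Theta\left(\sqrt n+\frac n{e^3}\right)\right),\]
with constants independent of $n$, $F$, and~$q$.
\end{theorem}
\begin{proof}
Define $P_D$ using the Specht modules of $\mathcal H_n$. It is enough to check (i)--(iii) with $e$ in place of $p$, since the proof of \Cref{theorem:main} then applies unchanged.

Property (i) holds because every simple module is a quotient of a Specht module \cite[Chapter~3]{Mathas}. Two Specht modules lie in the same block only if their partitions have the same $e$-core \cite[Chapter~5]{Mathas}. So the Specht module of an $e$-core is the only one in its block, and it is simple by the unitriangularity of the decomposition matrix. This is (iii).

For (ii), first let $F=\mathbb C$. The functions $P_D$ then lie in the basic representation of $\widehat{\mathfrak{sl}}_e$, realized as $\mathbb C[\pp_k\colon e\nmid k]$ \cite{LLT,Ariki}. For general $F$, each column of the decomposition matrix is an integer combination of the columns for the complex Hecke algebra with the same~$e$ \cite[Theorem~6.35]{Mathas}. In either case, $\pp_m^\perp P_D=0$ whenever $e$ divides~$m$.
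\end{proof}

\begin{thebibliography}{99}
\bibitem{AE} A.~Aggarwal and D.~Elboim. On the maximal dimension of an irreducible representation of the symmetric group. arXiv:2605.25995, 2026.
\bibitem{Agmon} S.~Agmon. \emph{Lectures on exponential decay of solutions of second-order elliptic equations}. Princeton University Press, 1982.
\bibitem{Ariki} S.~Ariki. On the decomposition numbers of the Hecke algebra of $G(m,1,n)$. \emph{J. Math. Kyoto Univ.}, 36:789--808, 1996.
\bibitem{BMSW} R.~L. Bivins, N.~Metropolis, P.~R. Stein, and M.~B. Wells. Characters of the symmetric groups of degree 15 and 16. \emph{Math. Tables Aids Comput.}, 8:212--216, 1954.
\bibitem{James} G.~D. James. On the minimal dimensions of irreducible representations of symmetric groups. \emph{Math. Proc. Cambridge Philos. Soc.}, 94:417--424, 1983.
\bibitem{JK} G.~D. James and A.~Kerber. \emph{The representation theory of the symmetric group}. Addison-Wesley, 1981.
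\bibitem{KMT} A.~Kleshchev, L.~Morotti, and P.~H. Tiep. Lower bounds for dimensions of irreducible representations of symmetric groups. \emph{Proc. Amer. Math. Soc.}, 148, 2020.
\bibitem{KN} L.~Kuipers and H.~Niederreiter. \emph{Uniform distribution of sequences}. Wiley, 1974.
\bibitem{LLT} A.~Lascoux, B.~Leclerc, and J.-Y. Thibon. Hecke algebras at roots of unity and crystal bases of quantum affine algebras. \emph{Comm. Math. Phys.}, 181:205--263, 1996.
\bibitem{Lieb} E.~H. Lieb. Thomas--Fermi and related theories of atoms and molecules. \emph{Rev. Modern Phys.}, 53:603--641, 1981.
\bibitem{LS} B.~F. Logan and L.~A. Shepp. A variational problem for random Young tableaux. \emph{Adv. Math.}, 26:206--222, 1977.
\bibitem{Macdonald} I.~G. Macdonald. \emph{Symmetric functions and Hall polynomials}. Oxford University Press, second edition, 1995.
\bibitem{Malle} G.~Malle. On Willems' conjecture on Brauer character degrees. arXiv:2012.08765, 2020.
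\bibitem{Mathas} A.~Mathas. \emph{Iwahori--Hecke algebras and Schur algebras of the symmetric group}. American Mathematical Society, 1999.
\bibitem{McKay} J.~McKay. The largest degrees of irreducible characters of the symmetric group. \emph{Math. Comp.}, 30:624--631, 1976.
\bibitem{Navarro} G.~Navarro. \emph{Characters and blocks of finite groups}. Cambridge University Press, 1998.
\bibitem{Okounkov} A.~Okounkov. Infinite wedge and random partitions. \emph{Selecta Math. (N.S.)}, 7:57--81, 2001.
\bibitem{Rostam1} S.~Rostam. Core size of a random partition for the Plancherel measure. arXiv:2111.05970, 2021.
\bibitem{Rostam2} S.~Rostam. Limit shape for regularisation of large partitions under the Plancherel measure. arXiv:2302.07115, 2023.
\bibitem{VK} A.~M. Vershik and S.~V. Kerov. Asymptotic of the largest and the typical dimensions of irreducible representations of a symmetric group. \emph{Funct. Anal. Appl.}, 19:21--31, 1985.
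\end{thebibliography}
\end{document}
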